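# A birational Lefschetz theorem for Fano manifolds, with an application to the cone conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a Fano manifold of pseudoindex $\iota$. We prove that the irrelevant locus of its Cox ring has codimension at least $\iota$. We deduce that every smooth ample subvariety of codimension at most $\iota-2$ and dimension at least three is a Mori dream space with the same cones and Mori chambers as $Y$. For smooth Calabi–Yau complete intersections of at most $\iota-1$ ample divisors, of dimension at least three, the movable cone is tiled by copies of $\operatorname{Mov}(Y)$, and the Morrison–Kawamata cone conjecture holds. We also answer the question of Lozano Huerta and Massarenti on complete quadrics and complete collineations.

## 1. Introduction

We work over $\mathbb C$. Lozano Huerta and Massarenti [LM] asked when a projective variety $Y$ determines the birational geometry of a subvariety $X$. They call Mori dream spaces $X\subset Y$ *birational twins* if restriction identifies their Picard groups, their effective, movable and nef cones, and their Mori chamber decompositions. Twins are *strong* if the stable base locus decompositions also agree.

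### Previous results

Such a principle fails in general. An ample divisor can have a larger nef cone than the ambient variety [HLW], and an ample divisor in $\mathbb P^1\times\mathbb P^n$ need not be a Mori dream space [Ot2].

The main positive result is due to Hausen, Jow and Artebani–Laface [Ha, Jo, AL]. Let $Y$ be a smooth Mori dream space of dimension at least four whose irrelevant locus has codimension at least three. Then a smooth ample divisor has Cox ring $\operatorname{Cox}(Y)/(f)$ and the same nef cone as $Y$, and its Mori chambers are unions of chambers of $Y$. The hypothesis concerns the Cox ring, which is usually unknown. Wang [Wa] proved that smooth ample divisors are Mori dream spaces when all extremal contractions of $Y$ are fibrations of relative dimension at least two.

For a Calabi–Yau manifold $X$, the Morrison–Kawamata cone conjecture predicts rational polyhedral fundamental domains for $\operatorname{Bir}(X)$ on $\operatorname{Mov}^e(X)=\overline{\operatorname{Mov}}(X)\cap\operatorname{Eff}(X)$, and for $\operatorname{Aut}(X)$ on $\operatorname{Nef}^e(X)=\operatorname{Nef}(X)\cap\operatorname{Eff}(X)$. Kollár [Ko] determined the nef cone of smooth anticanonical divisors in Fano manifolds of dimension at least four. For complete intersections of ample divisors, the movable statement was known for Mori dream spaces and in special families, notably:

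* general complete intersections of at most $\min n_i$ divisors in $\prod\mathbb P^{n_i}$ (Cantat–Oguiso [CO], Yáñez [Ya]), and those of multidegree one [Wa, HSY];
* anticanonical divisors in Fano manifolds with no birational extremal contraction [Wa];
* general anticanonical divisors in $\mathbb P^1\times\mathbb P_{\mathbb P^{n-2}}(\mathcal O\oplus\mathcal O(i))$ (Artebani–Laface–Ugaglia [ALU]).

### New results

Let $Y$ be a Fano manifold. Its *pseudoindex* $\iota$ is the minimum of $-K_Y\cdot C$ over rational curves $C\subset Y$. Put $\bar Y=\operatorname{Spec}\operatorname{Cox}(Y)$. The *irrelevant locus* $Z\subset\bar Y$ is the common zero set of all sections of ample line bundles. Let $U\subset\bar Y$ be the open set where some section of a big line bundle is nonzero. We write $\mathbf B(L)$ for the stable base locus of $L$.

**Theorem A.** *We have $\operatorname{codim}_{\bar Y}Z\ge\iota$ and $\operatorname{codim}_U(Z\cap U)\ge\iota+1$. Consequently $H^q(Y,L)=0$ for every line bundle $L$ and $0<q<\iota-1$.*

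Ample subvarieties are understood in the sense of Ottem [Ot1]. They include complete intersections of ample divisors and, more generally, zero loci of the expected codimension of sections of ample vector bundles.

**Theorem B.** *Let $X\subset Y$ be a smooth ample subvariety of dimension at least three and codimension $k\le\iota-2$.*

1. *$X$ is a Mori dream space. Restriction identifies $\operatorname{Pic}_{\mathbb Q}$, $\operatorname{Eff}$, $\operatorname{Mov}$, $\operatorname{Nef}$ and the Mori chamber decompositions of $Y$ and $X$. Moreover $\mathbf B(L|_X)=\mathbf B(L)\cap X$ for all $L$.*
2. *The small $\mathbb Q$-factorial modifications (SQMs) of $X$ are exactly the normalizations of the strict transforms of $X$ in the SQMs of $Y$.*
3. *If $X$ is the complete intersection of ample divisors $\{f_i=0\}$, then $X$ and $Y$ are birational twins and $\operatorname{Cox}(X)=\operatorname{Cox}(Y)/(f_1,\dots,f_k)$. If the divisors are general members of base point free systems, the twins are strong.*

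Both theorems are sharp. For $Y=\mathbb P^k\times\mathbb P^N$ with $N\ge\max(k,3)$, we have $\iota=\operatorname{codim}Z=k+1$ and $H^k(\mathcal O(-k-1,0))\ne0$. The class $\mathcal O(0,1)$ is not big, but it becomes big on a complete intersection of $k$ ample divisors.

In the borderline codimension $\iota-1$, the principle survives for Calabi–Yau manifolds up to birational automorphisms.

**Theorem C.** *Let $X\subset Y$ be a smooth complete intersection of ample divisors $A_1,\dots,A_k$, with $\sum A_i\sim-K_Y$ and $\dim X\ge3$. Assume one of the following:*

* *(i) $k\le\iota-1$;*
* *(ii) $k=1$, and no SQM of $Y$ (including $Y$) has an elementary contraction mapping a divisor onto a subvariety of dimension $\dim Y-2$ in a birational target.*

*Then:*

1. *There are birational involutions $\sigma_1,\dots,\sigma_r$ of $X$, with $r\ge0$, generating a subgroup $W\cong(\mathbb Z/2)^{*r}$ of finite index in $\operatorname{Bir}(X)$. The cone $\operatorname{Mov}(Y)$ is a fundamental domain for $W$ on $\operatorname{Mov}^e(X)$.*
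2. *Every minimal model of $X$ is isomorphic to the strict transform of $X$ in an SQM of $Y$. In particular, there are finitely many up to isomorphism.*
3. *The movable and nef cone conjectures hold for every minimal model of $X$, and every nef divisor on such a model is semiample.*

No generality assumption is made on $X$. The inequality $\iota\ge k$ is automatic, so (i) fails only when $Y$ contains a rational curve of degree one on every $A_i$. Theorem C contains the cases of the cone conjecture listed above from [CO, Ya, ALU], and Wang's theorem on anticanonical divisors. We do not settle the case $k=\iota$ beyond (ii); the multidegree-one examples belong to that case.

Finally, let $\mathcal X(n)_i$ be obtained from the projective space of $(n+1)\times(n+1)$ matrices by successively blowing up the loci of rank at most $1,\dots,i$. Let $\mathcal Q(n)_i\subset\mathcal X(n)_i$ be the analogue for symmetric matrices. For $i=n-1$ these are the spaces of complete collineations and complete quadrics. Question 1.3 of [LM] asks whether they are twins for $n,i\ge4$.

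**Theorem D.** *$\mathcal Q(n)_i$ and $\mathcal X(n)_i$ are strong birational twins for all $n$ and $i$.*

The main new idea is in the proof of Theorem A. We regard $Z$ as the indeterminacy locus of $\bar Y\dashrightarrow Y$ and run a minimal model program over a slice transversal to $Z$. If the slice has small dimension, the optimal bend-and-break bound of Jovanovic–Lehmann–Riedl [JLR] forces every step to preserve the map to $Y$. The map then extends across $Z$, which is impossible.

## 2. Cox rings and GIT fans

Let $Y$ be a smooth Mori dream space with free Picard group of rank $\rho$. Fano manifolds qualify by [BCHM]. The ring $R=\operatorname{Cox}(Y)$ is a finitely generated factorial domain, and $T=\operatorname{Hom}(\operatorname{Pic}Y,\mathbb C^*)$ acts on $\bar Y=\operatorname{Spec}R$. The set $Z$ has codimension at least two, and $\hat Y=\bar Y\setminus Z$ is a $T$-torsor over $Y$. For a subvariety $X\subset Y$, let $\hat X\subset\hat Y$ be its preimage and $\bar X\subset\bar Y$ the closure of $\hat X$.

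The *orbit cone* $\omega(x)$ of $x\in\bar Y$ is spanned by the degrees of the homogeneous functions not vanishing at $x$. For a closed irreducible $T$-stable subset $V$ and a rational class $L$, put $V^{ss}(L)=\{x\in V:L\in\omega(x)\}$. We use the following standard facts [HK], [ADHL, Chapter 3].

**(G1)** The faces of $\omega(x)$ are orbit cones of points of $\overline{Tx}$. Sorting the classes $L$ with $V^{ss}(L)\neq\emptyset$ by their semistable sets gives the relative interiors of the cones of a fan $\Sigma(V)$. This fan has convex support and depends only on the set of orbit cones of $V$. Normalization does not change orbit cones.

**(G2)** $\Sigma(\bar Y)$ is the Mori chamber decomposition of $\operatorname{Eff}(Y)$. The set $\hat Y\cap\bar Y^{ss}(L)$ is the preimage of $Y\setminus\mathbf B(L)$. Points of $\hat Y$ satisfy $\omega(x)\supset\operatorname{Nef}(Y)$, so $\dim\omega(x)<\rho$ implies $x\in Z$.

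**(G3)** A *chamber* is a maximal cone $\mathcal C$ of this fan. Write $\bar Y^{ss}(\mathcal C)$ and $\mathbf B(\mathcal C)$ for the sets attached to its interior points. The geometric quotient $Y_{\mathcal C}=\bar Y^{ss}(\mathcal C)/T$ is the ample model of these classes, and every class on $Y$ descends to a $\mathbb Q$-Cartier class on it. It contains $Y\setminus\mathbf B(\mathcal C)$ as an open subset, with complement
$$N_{\mathcal C}=(Z\cap\bar Y^{ss}(\mathcal C))/T .$$
The SQMs of $Y$ are the $Y_{\mathcal C}$ with $\mathcal C\subset\operatorname{Mov}(Y)$, and for these $\mathcal C=\operatorname{Nef}(Y_{\mathcal C})$. Any other chamber contains the class of a prime divisor contracted by $Y\dashrightarrow Y_{\mathcal C}$, and this divisor lies in $\mathbf B(\mathcal C)$.

**Lemma 2.1.** *If $V$ contains $Z$ and meets $\hat Y$, then $\Sigma(V)=\Sigma(\bar Y)$.*

*Proof.* The orbit cone of a general point of $\bar Y$ is $\operatorname{Eff}(Y)$, so its proper faces are orbit cones of points of $Z$. The support of $\Sigma(V)$ contains these faces and an ample class. Hence it equals $\operatorname{Eff}(Y)$.

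It remains to show that $V^{ss}(L)=V^{ss}(L')$ implies $\bar Y^{ss}(L)=\bar Y^{ss}(L')$ for effective $L,L'$. Suppose instead that $L\in\omega(x)$ and $L'\notin\omega(x)$. The segment from $L$ to $L'$ leaves $\omega(x)$ at a rational point $L''$. This point lies in a face $\omega(x')$ of dimension less than $\rho$, possibly $\omega(x)$ itself. Then $x'\in Z\subset V$ is semistable for $L''$ but not for $L'$. By convexity, however, $L''$ and $L'$ lie in the same relatively open cone of $\Sigma(V)$. This is a contradiction. ∎

## 3. Proof of Theorem A

We use the following improvement of Kawamata's length bound.

**Length bound** [JLR]. *Let $(V,\Delta)$ be a projective log canonical pair, and let $F$ be a positive-dimensional component of a fibre of a $(K_V+\Delta)$-negative extremal contraction. Then $F$ contains a rational curve $C$ with $-(K_V+\Delta)\cdot C\le\dim F+1$.*

Using a length bound to make an MMP trivial on a nef divisor is a familiar device; see for example [BZ]. Here it bounds the size of a base locus.

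**Lemma 3.1.** *Let $V$ be a normal quasi-projective variety with $K_V$ $\mathbb Q$-Cartier. Let $\mathfrak d$ be a finite-dimensional linear system of Cartier divisors on $V$ without fixed components. Suppose that $\mathfrak d$ maps $V$ into a closed subvariety $Y\subset\mathbb P^N$ whose rational curves all have degree at least $d>0$.*

*If $(V,sD)$ is klt for some $D\in\mathfrak d$ and some rational $s>0$, then every component of the base locus of $\mathfrak d$ has codimension greater than $sd$.*

*Proof.* Suppose a component has codimension $c\le sd$. Shrink $V$ and cut by general very ample divisors. By Bertini's theorem, we may assume that $\dim V=c\ge2$ and that the base locus is finite and nonempty.

Let $V'$ be a normal projective compactification of $V$. Choose a projective resolution $\pi:V_0\to V'$ whose exceptional divisor $\sum E_j$ has simple normal crossings, such that $\mathfrak d$ induces a morphism $h_0:V_0\to Y$. Put
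$$M_0=h_0^*\mathcal O(1),\qquad \Delta_0=(1-\varepsilon)\sum E_j$$
for a small rational $\varepsilon>0$. Over $V$, the fixed part $\Phi$ of $\pi^*\mathfrak d$ is exceptional and satisfies $\Phi\le\pi^*D$. Thus, over $V$,
$$K_{V_0}+\Delta_0+sM_0\sim_{\mathbb Q}\pi^*(K_V+sD)+E,\qquad E=K_{V_0/V}+\Delta_0-s\Phi .$$
Since $(V,sD)$ is klt, every exceptional divisor over $V$ has positive coefficient in $E$.

Choose an effective $\Theta_0\sim_{\mathbb Q}sM_0$ with $(V_0,\Delta_0+\Theta_0)$ klt. By [BCHM, Corollary 1.4.2], a $(K_{V_0}+\Delta_0+\Theta_0)$-MMP over $V'$ with scaling terminates:
$$V_0\dashrightarrow V_1\dashrightarrow\dots\dashrightarrow V_l .$$
We claim that each $h_i:V_i\dashrightarrow Y$ is a morphism.

Assume this for $i$. Then $M_i=h_i^*\mathcal O(1)$ is nef and $\Theta_i\sim_{\mathbb Q}sM_i$. The ray contracted at the next step is therefore $(K_{V_i}+\Delta_i)$-negative, and $(V_i,\Delta_i)$ is klt. The contraction is birational, so its fibres have dimension at most $c-1$. The length bound gives a rational curve $C$ in the ray with
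$$sM_i\cdot C<-(K_{V_i}+\Delta_i)\cdot C\le c\le sd .$$
Hence $M_i\cdot C<d$, and $h_i(C)$ must be a point. So $h_i$ factors through the contraction, and $h_{i+1}$ is a morphism. This proves the claim.

Over $V$, the transform of $E$ on $V_l$ is effective, exceptional and relatively nef. It vanishes by the negativity lemma. Thus $V_l\to V'$ is small over $V$. There, the pullback of $\mathfrak d$ and the free system defining $h_l$ agree in codimension one, so they coincide. Hence $\mathfrak d$ has no base points, a contradiction. ∎

Now let $Y$ be a Fano manifold. Fix $m\ge2$ with $-mK_Y$ very ample, and a smooth divisor $D_Y\in|-mK_Y|$. Its equation defines a principal divisor $D$ on $\bar Y$. The next lemma is a variant of the results of [GOST, KO] on singularities of Cox rings.

**Lemma 3.2.** *The pair $(\bar Y,\frac1mD)$ is klt on $U$. For $0\le s<1/m$, the pair $(\bar Y,sD)$ is klt everywhere.*

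*Proof.* Since $R$ is factorial, $K_{\bar Y}$ is Cartier. A basis of $\operatorname{Pic}Y$ compactifies $\hat Y$ to a $(\mathbb P^1)^\rho$-bundle $p:P\to Y$. Its boundary $\partial=P\setminus\hat Y$ satisfies $K_P+\partial\sim p^*K_Y$. So there is a rational $m$-canonical form $\theta$ with divisor $-m\partial-p^*D_Y$ on $P$.

On $\bar Y$ the divisor of $\theta$ is $-D$, because $\operatorname{codim}Z\ge2$. Hence a divisorial valuation $v$ over $\bar Y$ has the same discrepancy for $(\bar Y,\frac1mD)$ as for the simple normal crossing pair $(P,\partial+\frac1mp^*D_Y)$. This discrepancy is at least $-1$.

Suppose it equals $-1$. Then the centre of $v$ on $P$ is a stratum of $\partial$, so $v$ is trivial on $\mathbb C(Y)$. The value of $v$ on a nonzero homogeneous rational function therefore depends only on its degree. This defines a linear form $\lambda$ on $\operatorname{Pic}Y$. It is nonzero, since the components of $\partial$ have homogeneous local equations.

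As $v\ge0$ on $R$, we have $\lambda\ge0$ on $\operatorname{Eff}(Y)$. Hence $\lambda>0$ on big classes, and every section of a big line bundle vanishes on the centre of $v$ in $\bar Y$. This centre is thus disjoint from $U$ and contained in $D$. Both assertions follow. ∎

*Proof of Theorem A.* The space $H^0(Y,-mK_Y)\subset R$ defines a linear system on $\bar Y$ with base locus $Z$. It maps $\bar Y$ to $Y$, embedded by $|-mK_Y|$, where all rational curves have degree at least $m\iota$.

Apply Lemma 3.1 on $\bar Y$ and let $s$ increase to $1/m$. This gives $\operatorname{codim}Z\ge\iota$. Applying it on $U$ with $s=1/m$ gives $\operatorname{codim}(Z\cap U)>\iota$.

Finally, $\bar Y$ is klt and hence Cohen–Macaulay. For $0<q<\iota-1$ we obtain
$$\bigoplus_L H^q(Y,L)=H^q(\hat Y,\mathcal O)=H^{q+1}_Z(R)=0. \qquad∎$$

We record a consequence for complete intersections.

**Lemma 3.3.** *Let $X\subset Y$ be a smooth positive-dimensional complete intersection of $k$ ample divisors $\{f_i=0\}$, and assume $\operatorname{codim}Z\ge k+1$. Then $\bar X=\operatorname{Spec}R/(f_1,\dots,f_k)$ and $\bar X\supset Z$. Moreover, $\bar X$ is normal in any open subset of $\bar Y$ in which $Z$ has codimension at least $k+2$.*

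*Proof.* The zero set of the $f_i$ is $\hat X\cup Z$, and all its components have codimension at most $k$. So it is irreducible of codimension $k$, and the smooth variety $\hat X$ is dense in it. Since $R$ is Cohen–Macaulay, so is $R/(f_1,\dots,f_k)$. Serre's criteria give reducedness and the normality statement. ∎

## 4. Proof of Theorem B

We need two properties of a smooth ample subvariety $X$ of codimension $k$ [Ot1, §§4–5]:

* $H^j(Y,\mathbb Q)\to H^j(X,\mathbb Q)$ is an isomorphism for $j<\dim X$;
* $H^q(Y\setminus X,\mathcal F)=0$ for all quasi-coherent $\mathcal F$ and $q\ge k$.

The first gives $H^1(X,\mathcal O_X)=0$ and $\operatorname{Pic}(X)_{\mathbb Q}=\operatorname{Pic}(Y)_{\mathbb Q}$. For complete intersections, it holds over $\mathbb Z$ by Sommese's theorem [La, Theorem 7.1.1], so that $\operatorname{Pic}X=\operatorname{Pic}Y$.

**Step 1: $Z\subset\bar X$.** Otherwise choose $h\in R$ vanishing on $\bar X$ but not on $Z$. The open set $\hat Y_h=\{h\ne0\}\subset\hat Y$ is affine over $Y\setminus X$. Hence $H^q(\hat Y_h,\mathcal O)=0$ for $q\ge k$.

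Let $c$ be the codimension of a component of $Z\cap\{h\neq0\}$. Grothendieck's nonvanishing theorem, applied at its generic point, gives
$$H^{c-1}(\hat Y_h,\mathcal O)=H^c_Z(R_h)\ne0 .$$
This is a contradiction, since $c\ge k+2$ by Theorem A.

**Step 2: chambers and base loci.** The set $Z=\bar X\setminus\hat X$ has codimension at least two in $\bar X$. Therefore
$$\bigoplus_{L\in\operatorname{Pic}Y}H^0(X,L|_X)=\mathcal O(\hat X)$$
is the normalization of $\mathcal O(\bar X)$, and is finitely generated. This is the Cox ring of $X$, up to passing to a finite-index subgroup of the grading group.

By [HK], $X$ is a Mori dream space with Mori chamber decomposition $\Sigma(\bar X)$. By Lemma 2.1 this fan equals $\Sigma(\bar Y)$. In particular, the effective cones agree, and so do the nef cones. Since normalization preserves orbit cones, $\mathbf B(L|_X)=\mathbf B(L)\cap X$.

**Step 3: movable cones.** If $\mathcal C\not\subset\operatorname{Mov}(Y)$, then $\mathbf B(\mathcal C)$ contains a prime divisor. This divisor meets $X$, because restriction is injective on $\operatorname{Pic}_{\mathbb Q}$. By Step 2, $\mathcal C\not\subset\operatorname{Mov}(X)$.

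Conversely, suppose $\mathcal C\subset\operatorname{Mov}(Y)$ but $\mathcal C\not\subset\operatorname{Mov}(X)$. Then $\mathcal C$ contains the class of an exceptional prime divisor of a birational contraction of $X$. Let $L\in\operatorname{Pic}Y$ be a positive multiple of this class. We have $h^0(X,jL)\le1$ for all $j>0$, so $L$ lies on the boundary of $\operatorname{Eff}(X)=\operatorname{Eff}(Y)$.

Choose a nonzero integral form $\lambda$ that is nonnegative on $\operatorname{Eff}(Y)$ and vanishes at $L$. View it as a one-parameter subgroup of $T$. For every $x\in\bar Y$, the limit $x_0=\lim_{t\to0}\lambda(t)x$ exists and lies in $Z$. Moreover $f(x)=f(x_0)$ for $f\in H^0(Y,jL)$.

Since $Z\subset\bar X$, the restriction $H^0(Y,jL)\to H^0(X,jL)$ is therefore injective. So $h^0(Y,jL)\le1$ for all $j>0$, which is impossible for a nonzero movable class. This proves (1).

For $\mathcal C\subset\operatorname{Mov}(Y)$, the strict transform of $X$ in $Y_{\mathcal C}$ is $\bar X^{ss}(\mathcal C)/T$. By Step 2, its normalization is the model of $X$ attached to $\mathcal C$. This proves (2).

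**Step 4: complete intersections.** The formula for $\operatorname{Cox}(X)$ follows from Step 2 and Lemma 3.3.

Now let the divisors be general in base point free systems. There are only finitely many stable base loci on $Y$, so we may assume generality with respect to all of them. Let $V$ be a component of some $\mathbf B(L)$, and put $j=\dim V$.

If $j<k$, let $X_j$ be the intersection of the first $j$ divisors, with $X_0=Y$. Then $\mathbf B(L|_{X_j})=\mathbf B(L)\cap X_j$ has an isolated point. But stable base loci have no isolated points [ELMNP, Proposition 1.1]. Hence $\dim V\ge k$.

By generality, $V\cap X$ is then not contained in any $\mathbf B(L')$ that does not contain $V$. So $\mathbf B(L)\cap X=\mathbf B(L')\cap X$ implies $\mathbf B(L)=\mathbf B(L')$. This proves (3). ∎

**Remark.** Steps 1–3 use the Fano hypothesis only through $\operatorname{codim}Z\ge k+2$. For $k=1$, they show that the chambers in Jow's theorem never merge.

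## 5. Proof of Theorem C

Put $e=\dim X$ and $\Pi=\operatorname{Mov}(Y)$. As in §4, $\operatorname{Pic}X=\operatorname{Pic}Y$ and $H^1(X,\mathcal O_X)=0$. Since $K_X\sim0$, birational maps between minimal models of $X$ are isomorphisms in codimension one.

We use the Hodge index theorem in the following form. On a normal projective $e$-fold with ample class $L$, the equalities $D\cdot L^{e-1}=D^2\cdot L^{e-2}=0$ imply $D\equiv0$.

### Step 0: a codimension estimate

We claim:

> $(*)$ $\operatorname{codim}Z\ge k+1$, and $N_{\mathcal C}$ has codimension at least $k+2$ in $Y_{\mathcal C}$ for every chamber $\mathcal C$ that lies in $\Pi$ or shares a facet with a chamber in $\Pi$.

In case (i), this follows from Theorem A, because $\bar Y^{ss}(\mathcal C)\subset U$.

In case (ii), the first inequality is automatic. For the second, we use a standard discrepancy argument (compare [Ca]). If $\mathcal C\subset\Pi$, then $N_{\mathcal C}$ is the base locus of $|-mK_{Y_{\mathcal C}}|$ for sufficiently divisible $m$. The exceptional divisors over $Y$ and over $Y_{\mathcal C}$ are the same, and each satisfies
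$$a(E,Y_{\mathcal C})=a(E,Y)+\tfrac1m\operatorname{ord}_E|-mK_{Y_{\mathcal C}}|\ge1 .$$
The inequality is strict when the centre lies in $N_{\mathcal C}$. Thus $Y_{\mathcal C}$ is terminal, and hence smooth in codimension two. Blowing up a codimension-two component of $N_{\mathcal C}$ would give discrepancy exactly $1$. So $\operatorname{codim}N_{\mathcal C}\ge3$.

If $\mathcal C'\not\subset\Pi$ shares a facet with $\mathcal C$, then $Y_{\mathcal C}\to Y_{\mathcal C'}$ is an elementary divisorial contraction. The set $N_{\mathcal C'}$ lies in the union of the images of $N_{\mathcal C}$ and of the exceptional divisor. By (ii), it has codimension at least three.

### Step 1: restricting models

Let $\mathcal C$ be as in $(*)$. By Lemmas 3.3 and 2.1, $X_{\mathcal C}=\bar X^{ss}(\mathcal C)/T$ is a nonempty normal subvariety of $Y_{\mathcal C}$. It contains $X\setminus\mathbf B(\mathcal C)$ as an open set, with complement $N_{\mathcal C}$ of codimension at least two.

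Let $L$ be a rational class interior to $\mathcal C$, and let $m$ be large and divisible. A section of $mL|_X$ restricts to $X\setminus\mathbf B(\mathcal C)$ and extends to $X_{\mathcal C}$ by normality. It then extends to $Y_{\mathcal C}$ by Serre vanishing, so it comes from $H^0(Y,mL)$. Therefore
$$\mathbf B(L|_X)=\mathbf B(\mathcal C)\cap X. \tag{5.1}$$

### Step 2: if $\mathcal C\subset\Pi$, then $X_{\mathcal C}$ is a minimal model of $X$

Suppose $\mathbf B(\mathcal C)$ contains a prime divisor $E$ of $X$. Choose $D\in\operatorname{Pic}Y$ with $D|_X\sim E$. Then $D$ is trivial on $X\setminus\mathbf B(\mathcal C)$, so it is $\mathbb Q$-linearly trivial on $X_{\mathcal C}$.

Let $X'$ be a general complete intersection of members of the systems $|dA_i|$, with $d\gg0$. Step 1 applies to $X'$ as well. Both $X_{\mathcal C}$ and $X'_{\mathcal C}$ are irreducible proper intersections of $k$ effective $\mathbb Q$-Cartier divisors on $Y_{\mathcal C}$. Both therefore have class a positive multiple of $A_1\cdots A_k$. For $L$ ample on $Y_{\mathcal C}$, we get
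$$D\cdot L^{e-1}\cdot X'_{\mathcal C}=D^2\cdot L^{e-2}\cdot X'_{\mathcal C}=0 .$$
So $D\equiv0$ on $X'_{\mathcal C}$.

On the other hand, cut $X'$ by $e-1$ general members of a very ample system $|H|$ on $Y$. The resulting curve $C$ misses $\mathbf B(\mathcal C)$, which has codimension at least two in $Y$. So $C$ lies in $X'_{\mathcal C}$. But $D\cdot C=d^k\,E\cdot H^{e-1}>0$, a contradiction.

Thus $X\dashrightarrow X_{\mathcal C}$ is an isomorphism in codimension one. Every divisor class on $X_{\mathcal C}$ comes from $Y_{\mathcal C}$, so $X_{\mathcal C}$ is $\mathbb Q$-factorial. It is therefore a minimal model. The rational classes of $\mathcal C$ are semiample on it, and the interior ones are ample. In particular, $\Pi\subset\operatorname{Mov}^e(X)$.

### Step 3: the facets of $\Pi$

**Claim.** *Let $\tau$ be a facet of $\Pi$, cut out by a rational linear form $\lambda$ that is nonnegative on $\Pi$. Then one of the following holds.*

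* *(a) $\lambda\ge0$ on $\overline{\operatorname{Mov}}(X)$.*
* *(b) $\lambda\ge0$ on $\operatorname{Eff}(Y)$, and a birational involution of $X$ acts on $N^1(X)$ as a reflection with fixed hyperplane $\lambda^\perp$. Moreover, every rational class in $\lambda^\perp\cap\operatorname{Eff}(X)$ lies in $\operatorname{Eff}(Y)$.*

*Proof.* Choose a chamber $\mathcal C\subset\Pi$ with a facet in $\tau$.

Suppose first that $\tau$ meets the interior of $\operatorname{Eff}(Y)$. Let $\mathcal C'$ be the chamber on the other side of this facet. Then $\mathbf B(\mathcal C')$ contains a divisor. By (5.1), no rational interior class of $\mathcal C'$ is movable on $X$. If some $M\in\overline{\operatorname{Mov}}(X)$ had $\lambda(M)<0$, the cone spanned by $M$ and $\mathcal C$ would contain a nonempty open subset of $\mathcal C'$. The rational points of that subset would be movable on $X$. So (a) holds.

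Now suppose that $\tau\subset\partial\operatorname{Eff}(Y)$, so that $\lambda\ge0$ on $\operatorname{Eff}(Y)$. The facet defines an elementary contraction of fibre type $\varphi:Y_{\mathcal C}\to S$. The base $S$ is $\mathbb Q$-factorial and $\varphi^*N^1(S)=\lambda^\perp$. Contracted curves have classes that are positive multiples of $\lambda$. Let $\pi=\varphi|_{X_{\mathcal C}}$.

If the curves contracted by $\pi$ cover a subset of codimension at most one in $X_{\mathcal C}$, then every movable divisor is nonnegative on a general such curve. So (a) holds.

Otherwise, $\pi$ is generically finite onto its image and contracts no divisor. Then $\dim S\ge e$. A general fibre $F$ of $\varphi$ has dimension at most $k$, and it misses $N_{\mathcal C}$ by $(*)$. Hence $F$ is a smooth projective subvariety of $Y$ with $K_F=K_Y|_F$.

In case (ii), $F\cong\mathbb P^1$. In case (i), $F$ is a Fano manifold of pseudoindex at least $k+1\ge\dim F+1$. Such a manifold is a projective space [CMS], and so $F\cong\mathbb P^k$. In both cases the degrees of the $A_i|_F$ are $k$ positive integers with sum $k+1$, so their product is $2$. Thus $\pi:X_{\mathcal C}\to S$ has degree two.

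Let $\sigma$ be the covering involution. Since $\pi$ contracts no divisor, every Weil divisor $D$ on $X_{\mathcal C}$ satisfies
$$D+\sigma^*D=\pi^*\pi_*D .$$
So the fixed space of $\sigma^*$ is exactly $\pi^*N^1(S)$. By Step 2 this is the hyperplane $\lambda^\perp\subset N^1(X)$, and $\sigma^*$ is a reflection. If $D$ is effective with class in $\lambda^\perp$, then $2[D]=\varphi^*[\pi_*D]\in\operatorname{Eff}(Y)$. This gives (b). ∎

### Step 4: the translates of $\Pi$ cover $\operatorname{Mov}^e(X)$

We adapt the degree-reduction argument of [CO]. Let $\lambda_1,\dots,\lambda_r$ define the facets of type (b), with involutions $\sigma_1,\dots,\sigma_r$. Write
$$s_j(M):=\sigma_j^*M=M+\lambda_j(M)\beta_j,\qquad\beta_j\ne0 .$$
Let $W\subset\operatorname{GL}(N^1(X))$ be the group generated by the $s_j$.

Let $H$ be ample on $Y$. The Khovanskii–Teissier inequality on a resolution of $\sigma_j$ gives $s_j(H)\cdot H^{e-1}\ge H^e$ on $X$. Since $\lambda_j(H)>0$, we get $\beta_j\cdot H^{e-1}\ge0$. By the Hodge index theorem, this polynomial in $H$ is not identically zero. We may therefore fix an integral ample $H$ such that the form $\xi(M)=M\cdot H^{e-1}$ is positive on every $\beta_j$. Then
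$$\lambda_j(M)<0\ \Longrightarrow\ \xi(s_jM)<\xi(M). \tag{5.2}$$

Let $\operatorname{Mov}^+(X)$ be the convex hull of the rational points of $\overline{\operatorname{Mov}}(X)$. Any $M\in\operatorname{Mov}^e(X)\cup\operatorname{Mov}^+(X)$ is a positive combination of finitely many integral pseudoeffective classes $D_i$. The numbers $\xi(wD_i)$ are nonnegative integers, so $\xi$ attains a minimum on the orbit $WM$.

At a minimum, every $\lambda_j$ is nonnegative by (5.2). The remaining facet inequalities of $\Pi$ hold by (a). So the minimizing class lies in $\Pi$. Together with Step 2, this gives
$$\operatorname{Mov}^e(X)=\operatorname{Mov}^+(X)=W\cdot\Pi. \tag{5.3}$$

### Step 5: the translates have disjoint interiors

Let $\Omega$ be the interior of $\overline{\operatorname{Mov}}(X)$, and put $\Omega_j=\Omega\cap\{\lambda_j<0\}$. We claim that the $\Omega_j$ are pairwise disjoint.

Otherwise, join $H$ to a general rational point of $\Omega_i\cap\Omega_j$. The segment crosses $\lambda_i^\perp$ and $\lambda_j^\perp$ at distinct points. Say it crosses $\lambda_j^\perp$ last, at a point $M$. Then $M$ is a rational class, effective on $X$, with $\lambda_j(M)=0$ and $\lambda_i(M)<0$. By (b) for $j$, we have $M\in\operatorname{Eff}(Y)$. This contradicts (b) for $i$.

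It follows that $s_j$ maps the interior $\Pi^\circ$, and each $\Omega_i$ with $i\ne j$, into $\Omega_j$. A nonempty reduced word $s_{j_1}\cdots s_{j_l}$ therefore maps $\Pi^\circ$ into $\Omega_{j_1}$, which is disjoint from $\Pi$. Hence $W\cong(\mathbb Z/2)^{*r}$, and $\Pi$ is a fundamental domain. In particular, the subgroup of $\operatorname{Bir}(X)$ generated by the $\sigma_j$ is identified with $W$.

### Step 6: conclusion

We use two results of Looijenga [Lo, Theorem 3.8, Proposition 4.1, Application 4.14]. Let $\Gamma$ be a group of lattice automorphisms preserving an open convex cone $C$ that contains no line. Let $C^+$ be the convex hull of the rational points of $\bar C$.

* If the $\Gamma$-translates of a rational polyhedral cone in $C^+$ cover $C$, then $\Gamma$ has a rational polyhedral fundamental domain on $C^+$.
* For rational polyhedral cones $\Pi_1,\Pi_2\subset C^+$, there are only finitely many distinct intersections $\gamma\Pi_1\cap\Pi_2$ with $\gamma\in\Gamma$.

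The first result and (5.3) give the movable cone conjecture.

The second shows that the $\operatorname{Bir}(X)$-orbit of $H$ meets $\Pi$ in a finite set. The stabilizer of $H$ consists of automorphisms preserving a polarization. It is finite, because $h^0(T_X)=h^1(\mathcal O_X)=0$. By (5.3), $W$ has finite index in $\operatorname{Bir}(X)$. This proves (1).

Let $X_1$ be a minimal model of $X$. Its ample cone is open in $\Omega$, so it meets the interior of some $w\mathcal C$ with $w\in W$ and $\mathcal C\subset\Pi$. By Step 2, $X_1\cong X_{\mathcal C}$ and $w\mathcal C\subset\operatorname{Nef}(X_1)$. This proves (2).

Define $\operatorname{Nef}^+(X_1)$ as the convex hull of the rational nef classes, and let $M\in\operatorname{Nef}^e(X_1)\cup\operatorname{Nef}^+(X_1)$. By (5.3), $M$ lies in the relative interior of a face $\tau$ of some $w\mathcal C$. The minimal model $X_2$ attached to $w\mathcal C$ has a morphism $X_2\to V$ such that $\tau$ is spanned by pullbacks of semiample classes and $M$ is the pullback of an ample class.

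Since $M$ is nef on both $X_1$ and $X_2$, its two pullbacks to a common resolution agree, by the negativity lemma. Hence $X_1\dashrightarrow V$ is a morphism, and $\tau$ is spanned by semiample classes on $X_1$. So nef divisors on $X_1$ are semiample, and $\operatorname{Nef}^e(X_1)=\operatorname{Nef}^+(X_1)$.

Finally, the cones $w\mathcal C$ contained in $\operatorname{Nef}(X_1)$ cover its interior. Two such translates of the same chamber differ by a birational self-map of $X_1$ that takes an ample class to an ample class. Such a map is an automorphism. So these cones form finitely many $\operatorname{Aut}(X_1)$-orbits. Looijenga's first result, applied to the convex hull of a set of representatives, gives the nef cone conjecture. This proves (3). ∎

## 6. Proof of Theorem D

Put $Y=\mathcal X(n)_i$ and $X=\mathcal Q(n)_i$. By [LM, Theorem A and §3.1], these are smooth Mori dream spaces, and restriction identifies their Picard groups and their effective, movable and nef cones. Both Cox rings are generated by the sections defining the strict transforms of the minors and the exceptional divisors. So $\operatorname{Cox}(Y)\to\operatorname{Cox}(X)$ is surjective. Thus $\bar X=\operatorname{Spec}\operatorname{Cox}(X)$ and $\mathbf B(L|_X)=\mathbf B(L)\cap X$.

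The group $G=\operatorname{SL}_{n+1}\times\operatorname{SL}_{n+1}$ acts on $Y$. It is semisimple and simply connected, so the action lifts to $\bar Y$ and commutes with $T$. Orbit cones are therefore constant on $G$-orbits, and stable base loci are $G$-stable.

We claim that $G\cdot\bar X=\bar Y$. Given $y\in\bar Y$, choose an arc $\gamma\in\bar Y(\mathbb C[[t]])$ with $\gamma(0)=y$, whose generic point lies in $\hat Y$ over the open set of invertible matrices. Its image in $Y$ is represented by an invertible matrix over $\mathbb C((t))$. By the Smith normal form, some $g\in G(\mathbb C[[t]])$ makes this matrix diagonal, and in particular symmetric. The generic point of $g\gamma$ then lies in $\hat X$. So $g(0)y\in\bar X$, proving the claim.

It follows that $\bar X$ and $\bar Y$ have the same orbit cones. By (G1) and (G2), $X$ and $Y$ have the same Mori chamber decomposition. The claim also gives $Y=G\cdot X$, and hence
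$$\mathbf B(L)=G\cdot\mathbf B(L|_X).$$
So $\mathbf B(L)$ and $\mathbf B(L|_X)$ determine each other, and the stable base locus decompositions agree. ∎
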